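\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CW}{\mathcal W}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Fo}{\mathfrak o}
\newcommand{\Fp}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\bks}{\backslash}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\e}[1]{\wedge^{#1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
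\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{Simple central zeros of the exterior cube $L$-function of $\GU_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider families of cohomological cuspidal representations of the quasi-split group $\GU_6$ of a CM extension, with prescribed local components and sufficiently regular weight. We prove that in each family the exterior cube $L$-function vanishes at the center, infinitely often, to the least order allowed by its functional equation. In particular, infinitely many of these $L$-functions of degree $20$ have a simple central zero, and the associated Galois representations can be taken to have monodromy group containing $\SL_6$. The proof rests on a limit formula, which recovers a Siegel Eisenstein series from sums of exterior cube $L$-functions that all have the same root number.
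\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field with ring of adeles $\BA$, and let $E$ be a totally imaginary quadratic extension of $F$. Write $J_6$ for the antidiagonal matrix whose entries, read from the top, are $1,1,1,-1,-1,-1$, and put
$$
\GU_6=\{g\in\Res_{E/F}\GL_6\colon {}^t\bar gJ_6g=\lambda(g)J_6,\ \lambda(g)\in\mathbb G_m\}.
$$
All our representations have trivial central character, so we work with the adjoint group $G$ of $\GU_6$. It contains $H=\PGSp_6$, and its $L$-group is $\SL_6(\BC)\rtimes\Gal(E/F)$. The exterior cube representation of $\SL_6(\BC)$ has two extensions to this $L$-group. We denote by $\e3$ the one chosen in \cite[Section 3.1]{Z}.

Ginzburg and Rallis \cite{GR} found an integral representation of the exterior cube $L$-function of $\GL_6$, and Zhang \cite{Z} extended it to $\GU_6$. One restricts a cusp form to $H$ and integrates it against a Siegel Eisenstein series. Zhang used this integral to locate the poles of $L(s,\pi,\e3)$. He also conjectured that the non-vanishing of $L(\frac12,\pi,\e3)$ is detected by a unitary Ginzburg--Rallis period. The corresponding local models are studied in \cite{WZ} and \cite{GMZ}. For $\GL_6$, Pollack, Wan and Zydor \cite{PWZ} proved, under a hypothesis satisfied by tempered representations, that a non-zero period forces a non-zero central value.

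These results say nothing when the root number is $-1$, in which case the quantity of interest is $L'(\frac12,\pi,\e3)$. For $F=\BQ$ and cohomological $\pi$, these $L$-functions are the ones expected in the middle cohomology of the $9$-dimensional Shimura varieties of $\GU(3,3)$. By the Beilinson--Bloch conjecture, a simple central zero should correspond to a group of rank one of homologically trivial $4$-cycles. Simple central zeros are known in the families of quadratic twists of modular forms (\cite{BFH}, \cite{MM}). We know of no earlier result that produces them for exterior cube $L$-functions which do not factor. This is the purpose of the present paper.

Let us describe the families. We fix the following data.
\begin{itemize}
\item For each real place $\nu$, a generic discrete series representation $\sigma_\nu$ of $G(F_\nu)$. Its infinitesimal character is a sequence $a_{\nu,1}>\dots>a_{\nu,6}$ in $\frac12+\BZ$ with sum zero.
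\item A finite set $S$ of finite places, containing those ramified in $E$, and for each $\nu\in S$ a generic supercuspidal representation $\sigma_\nu$ of $G(F_\nu)$.
\item A finite place $\nu_0\notin S$, split in $E$ and prime to $6$. Thus $G(F_{\nu_0})\cong\PGL_6(F_{\nu_0})$.
\end{itemize}
Let $\CF$ be the set of globally generic cuspidal automorphic representations $\pi$ of $G(\BA)$ with the following properties: $\pi_\nu\cong\sigma_\nu$ for $\nu$ real or in $S$; $\pi_\nu$ is unramified at the finite places outside $S\cup\{\nu_0\}$; and $\pi_{\nu_0}$ is parabolically induced from a tempered representation of $\GL_1\times\GL_5$. We write $L(s,\pi,\e3)$ for the Euler product over the finite places outside $S\cup\{\nu_0\}$. Put
\begin{equation}\label{eq:sign}
\varepsilon(\CF)=\prod_{\nu\mid\infty}(-1)^{n_\nu}\prod_{\nu\in S}\gamma(\tfrac12,\sigma_\nu,\e3,\psi_\nu).
\end{equation}
Here $\gamma$ is Shahidi's gamma factor, $\psi$ is a non-trivial character of $F\bks\BA$, and $n_\nu$ is the number of pairs $1<j<k\le 6$ with $a_{\nu,1}+a_{\nu,j}+a_{\nu,k}<0$.

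\begin{thm}\label{thm:main}
There is a constant $c_0$, depending only on $E$, such that the following holds whenever $a_{\nu,i}-a_{\nu,i+1}\ge c_0$ for all $\nu$ and $i$.
\begin{enumerate}
\item\label{it:sign} Every $\pi\in\CF$ satisfies $(-1)^{\ord_{s=1/2}L(s,\pi,\e3)}=\varepsilon(\CF)$.
\item\label{it:even} If $\varepsilon(\CF)=1$, then $L(\frac12,\pi,\e3)\ne0$ for infinitely many $\pi\in\CF$.
\item\label{it:odd} If $\varepsilon(\CF)=-1$, then $L(s,\pi,\e3)$ has a simple zero at $s=\frac12$ for infinitely many $\pi\in\CF$.
\item\label{it:other} If $z\ne\frac12$ and $\frac12\le\Re(z)\le1$, then $L(z,\pi,\e3)\neq0$ for infinitely many $\pi\in\CF$.
\end{enumerate}
\end{thm}

We also show that the Satake parameters of these representations are Zariski dense (Theorem \ref{thm:dense}). This excludes lifts from smaller groups, and gives the next statement. Denote by $r_{\pi,\ell}$ the $6$-dimensional $\ell$-adic representation of $\Gal(\overline E/E)$ attached to $\pi$.

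\begin{cor}\label{cor:main}
Suppose that $S$ contains a place split in $E$, and fix $\nu_0$ and the $\sigma_\nu$ for $\nu\in S$. Let $\ell$ be a prime not lying below $S$, and let $r\in\{0,1\}$. For a suitable choice of the archimedean components, there are infinitely many $\pi\in\CF$ such that
$$
\ord_{s=1/2}L(s,\pi,\e3)=r
$$
and the Zariski closure of the image of $r_{\pi,\ell}$ contains $\SL_6$.
\end{cor}

We apply Zhang's integral to Poincar\'e series whose support at $\nu_0$ shrinks. This way of producing cusp forms with a non-zero period is well known; see Prasad and Schulze-Pillot \cite{PSP}. In the limit one obtains a Siegel Eisenstein series (Theorem \ref{thm:limit}), and that series vanishes at the center to order at most one. Derivatives of the same Eisenstein series govern the triple product $L$-function in the work of Gross and Kudla \cite{GK}.

The main difficulty is to keep control of the root number. If the support shrinks through principal congruence subgroups, nothing constrains the local sign at $\nu_0$. A simple zero of the global integral could then come from the local integral at $\nu_0$, and not from the $L$-function. A test function which isolates one principal series block would fix the sign, but in general it pairs to zero with a fixed Eisenstein series. We use a compact open subgroup which shrinks to a copy of $\SL_2(\Fo)$ inside $H$, together with a highly ramified character of it that is trivial on $H$. This pair forces the local root number to be $1$, and leaves the Eisenstein series unramified at $\nu_0$.

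These are theorems about families. We do not prove the conjectures of \cite{Z} on individual representations, nor a height formula for $L'(\frac12,\pi,\e3)$. The method gives no positive proportion, and it does not reach small weights.

Section \ref{sec:global} recalls the integral representation. Section \ref{sec:local} proves the convergence and non-vanishing of the local integrals, and constructs test functions. Section \ref{sec:sign} treats the place $\nu_0$ and computes the root number. The limit formula is proved in Section \ref{sec:limit}, and the results above in Section \ref{sec:zeros}.

\section{Integral representation}\label{sec:global}

\subsection{Notation}
The diagonal torus $A$ of $H$ is a maximal $F$-split torus of $G$. For
$$
t=\diag(t_1,t_2,t_3,\lambda t_3^{-1},\lambda t_2^{-1},\lambda t_1^{-1})
$$
the roots are $(e_i-e_j)(t)=t_i/t_j$ and $(e_i+e_j)(t)=t_it_j/\lambda$, and their inverses. We put $x_i=|t_i|\,|\lambda|^{-1/2}$. For a long root $\alpha$, the root subgroup $U_\alpha$ of $G$ lies in $H$. For a short root, $U_\alpha\cong\Res_{E/F}\mathbb G_a$ is the product of $U^+_\alpha=U_\alpha\cap H$ and the subgroup $U_\alpha^-$ of elements of trace zero.

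Let $P=MV$ be the upper triangular Siegel parabolic subgroup of $H$. Write $m(g,\lambda)$ for the element of $M$ with upper left block $g\in\GL_3$ and similitude $\lambda$.

It is convenient to use the maximal unipotent subgroup $N$ of $G$ with simple roots
$$
\beta_1=e_1-e_2,\qquad\beta_2=e_2+e_3,\qquad\beta_3=-2e_3.
$$
Put $N_H=N\cap H$ and $C=N\cap P$, so that $N_H=C\rtimes U_{\beta_3}$. Fix a generic character $\psi_N$ of $N(F)\bks N(\BA)$ which is trivial on $U^+_{\beta_1}$ and $U^+_{\beta_2}$. It is then trivial on $C$. As $G$ is adjoint, genericity does not depend on this choice.

We write $G_\nu=G(F_\nu)$, and similarly for other groups. For a finite place $\nu\notin S$, let $K_\nu$ be the standard hyperspecial subgroup of $G_\nu$. Then $K_{H,\nu}=K_\nu\cap H_\nu$ is hyperspecial in $H_\nu$, and we give both groups volume one. Finally $\|\cdot\|$ is a height function as in \cite[I.2.2]{MW}, with $\|g^{-1}\|=\|g\|$.

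\subsection{Global zeta integral}
Let $I(s)$ be the space of smooth functions on $H(\BA)$ with
$$
\phi_s(v\,m(g,\lambda)h)=\bigl(|\det g|\,|\lambda|^{-3/2}\bigr)^{s+2}\phi_s(h),\qquad v\in V(\BA).
$$
A \emph{section} $\phi$ will mean a standard section which is finite under a fixed maximal compact subgroup. Its Eisenstein series is $E(h,\phi_s)=\sum_{\gamma\in P(F)\bks H(F)}\phi_s(\gamma h)$. For a cusp form $\varphi$ on $G(\BA)$, the integral
$$
\CZ(s,\varphi,\phi)=\int_{H(F)\bks H(\BA)}\varphi(h)E(h,\phi_s)\ud h
$$
is meromorphic in $s$. For a function $W$ in the $(N_\nu,\psi_N)$-Whittaker model $\CW(\pi_\nu)$ of a generic representation, define
\begin{equation}\label{eq:local}
\CZ_\nu(s,W,\phi)=\int_{C_\nu\bks H_\nu}W(h)\phi_s(h)\ud h .
\end{equation}

\begin{pro}[{\cite{GR}, \cite[Sections 2.2, 3.3 and 4]{Z}}]\label{pro:euler}
There is a finite set $\Sigma_0$ of places, depending only on $E/F$ and $\psi_N$, with the following property. Let $\pi$ be a cuspidal automorphic representation of $G(\BA)$. If $\pi$ is not globally generic, then $\CZ(s,\varphi,\phi)=0$ for all $\varphi\in\pi$. Suppose that $\pi$ is globally generic, and that $\varphi$ and $\phi$ are factorizable and spherical outside a finite set $\Sigma\supset\Sigma_0$. Then, for $\Re(s)$ large and up to a non-zero constant,
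\begin{equation}\label{eq:euler}
\CZ(s,\varphi,\phi)=\frac{L^\Sigma(\frac{s+1}2,\pi,\e3)}{\zeta_F^\Sigma(s+2)\zeta_F^\Sigma(2s+2)}\prod_{\nu\in\Sigma}\CZ_\nu(s,W_\nu,\phi_\nu).
\end{equation}
For $\nu\notin\Sigma_0$ and any generic unramified representation of $G_\nu$, the integral \eqref{eq:local} of the normalized spherical data is the local factor of this quotient. Moreover, $L^\Sigma(s,\pi,\e3)$ is entire.
\end{pro}

In \cite{Z} the Whittaker functions are taken for the upper triangular unipotent subgroup, and an involution is inserted in the integral. Conjugating by a representative in $H(F)$ of the reflection in $2e_3$, and combining the two integrations in the local integral of \cite{Z}, gives the form \eqref{eq:local}.

\subsection{Two properties of the Eisenstein series}
The growth of an automorphic form is bounded in terms of the real parts of its cuspidal exponents (\cite[I.4 and IV.1]{MW}). So there is a constant $B$, independent of $\phi$, such that
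\begin{equation}\label{eq:growth}
|E(h,\phi_s)|\ll_\phi\|h\|^B\qquad(-1\le\Re(s)\le2),
\end{equation}
locally uniformly in $s$ away from the poles.

For an idele $y$ put $z(y)=\diag(y,y,y,y^{-1},y^{-1},y^{-1})$. For a function $\xi$ on $H(\BA)$ put $(\tau_y\xi)(h)=\xi(z(y)h)$. Set
$$
(\kappa_0,\kappa_1,\kappa_2,\kappa_3)=(6+3s,\ 4+s,\ 4-s,\ 6-3s)
$$
and
$$
D_y(s)=\prod_{j=1}^3\bigl(\tau_y-|y|^{\kappa_j}\bigr),\qquad c_y(s)=\prod_{j=1}^3\bigl(|y|^{\kappa_0}-|y|^{\kappa_j}\bigr).
$$

\begin{lm}\label{lm:constant}
The constant term $E_P$ of $E(\cdot,\phi_s)$ along $P$ satisfies $D_y(s)E_P=c_y(s)\phi_s$. If $\Re(s_0)\ge0$ and $|y|\ne1$ is close enough to $1$, then $\ord_{s_0}c_y$ is $1$ for $s_0=0$ and is $0$ otherwise.
\end{lm}

\begin{proof}
For $\Re(s)$ large, $E_P$ is a sum of four terms, indexed by the double cosets $P\bks H/P$ (cf.\ \cite{KR}). The term with $j=0$ is $\phi_s$. The normalized exponent of $\phi_s$ on $A$ is $(s-1,s,s+1)$. The shortest Weyl element in the $j$-th double coset changes the signs of the last $j$ entries and permutes the entries. Since $\rho=(3,2,1)$, the operator $\tau_y$ acts on the $j$-th term by $|y|^{\kappa_j}$. This proves the identity, which extends to all $s$ by continuation. The second assertion holds because the differences $\kappa_0-\kappa_j$ are $2s+2$, $4s+2$ and $6s$.
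\end{proof}

\section{Local zeta integrals}\label{sec:local}

In this section $\nu$ is any place of $F$, and we omit it from the notation. Let $\pi$ be an irreducible generic tempered representation of $G$. At a real place, $\CW(\pi)$ is the model of the Fr\'echet space of smooth vectors.

\subsection{Convergence}
On $A$, the modulus characters of the Borel subgroups of $G$ and $H$ with unipotent radicals $N$ and $N_H$ are
$$
\delta_G=x_1^{10}x_2^6x_3^{-2},\qquad\delta_H=x_1^6x_2^4x_3^{-2}.
$$
Write $H=N_HAK_H$. For $\epsilon>0$ and $k>0$, define a left $N_H$-invariant and right $K_H$-invariant function on $H$ by
$$
\Xi(t)=\delta_G(t)^{1/2}\prod_{i=1}^3|\beta_i(t)|^{-\epsilon}(1+|\beta_i(t)|)^{-k}.
$$
A right translate of $\Xi$ is bounded by a constant multiple of $\Xi$. The standard estimate for tempered Whittaker functions (\cite[Chapter 15]{Wa}, \cite{De}) gives
\begin{equation}\label{eq:gauge}
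|W(h)|\le q(W)\,\Xi(h),\qquad h\in H,
\end{equation}
where $q(W)<\infty$. In the real case $q$ can be taken to be a continuous seminorm.

\begin{lm}\label{lm:convergence}
Suppose that $\Re(s)>-1$. For small $\epsilon$ and large $k$ we have $\int_{C\bks H}\Xi|\phi_s|<\infty$, locally uniformly in $s$. In particular, $\CZ(s,W,\phi)$ is holomorphic for $\Re(s)>-1$.
\end{lm}

\begin{proof}
Put $\sigma=\Re(s)$ and
$$
\phi^\flat(h)=\int_{U_{\beta_3}}|\phi_s(uh)|\ud u .
$$
For $h\in K_H$, the Iwasawa decomposition in $\SL_2$ bounds the integrand by a multiple of $\max(1,|u|)^{-\sigma-2}$, which is integrable. The function $\phi^\flat$ is left $N_H$-invariant, and for $h\in tK_H$
\begin{equation}\label{eq:flat}
\phi^\flat(h)\ll(x_1x_2x_3)^{\sigma+2}x_3^{-2}.
\end{equation}
Our integral equals $\int_{N_H\bks H}\Xi\,\phi^\flat$. Now
$$
\delta_G^{1/2}\delta_H^{-1}(x_1x_2x_3)^{\sigma+2}x_3^{-2}=(x_1x_2x_3)^{\sigma+1}
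=\bigl(|\beta_1|\,|\beta_2|^2|\beta_3|^{1/2}\bigr)^{\sigma+1}.
$$
The $\beta_i$ are coordinates on $A$, and the three exponents are positive. The lemma follows.
\end{proof}

\subsection{Non-vanishing}
A version of the next lemma is stated in \cite[Section 4]{Z}. We give a proof in the range that we need, by following the global unfolding locally.

\begin{lm}\label{lm:nonzero}
If $\Re(s_0)>-1$, there are a section $\phi$ and $W\in\CW(\pi)$ with $\CZ(s_0,W,\phi)\ne0$. At a real place, $W$ can be taken to be $K$-finite.
\end{lm}

\begin{proof}
Consider the following subgroups of $N$:
$$
X_0=\prod_{i<j}U^-_{e_i+e_j},\qquad X_1=U_{2e_1}\prod_{j=2,3}U_{e_1\pm e_j},
$$
$$
X_2=X_1U_{e_2\pm e_3}U_{2e_2},\qquad X_3=U_{\beta_3}.
$$
Put $L=\{\diag(a,a,1,a,1,1)\}$, and define $P=P_0\supset P_1\supset\dots\supset P_4=C$ by
$$
P_1=\Bigl\{m\Bigl(\begin{pmatrix}*&*\\0&g'\end{pmatrix},\det g'\Bigr)\colon g'\in\GL_2\Bigr\}V,\qquad
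P_2=LCU_{2e_3},\qquad P_3=LC.
$$
For $i=0,1,2$, the group $P_i$ normalizes $X_i$, and $P_{i+1}$ is the stabilizer in $P_i$ of $\psi_N|_{X_i}$. We check the three cases.
\begin{itemize}
\item The group $X_0$ is the space of alternating $3\times3$ matrices $Y$. The group $V$ acts trivially, and $m(g,\lambda)$ acts by $Y\mapsto\lambda^{-1}gY\,{}^tg$. The character depends on $Y_{23}$, so its stabilizer is $P_1$.
\item On $X_1$ the character is supported on the root $\beta_1$. It is fixed by $CU_{2e_3}$. An element of $P_1$ fixes it exactly when $g'$ is upper triangular and $\beta_1$ is trivial on the diagonal part. This gives $P_2$.
\item On $X_2$ the character is fixed by $LC$. The commutator of $U_{2e_3}$ with $U^-_{e_2-e_3}$ has a non-zero component in $U^-_{\beta_2}$. So no non-trivial element of $U_{2e_3}$ fixes the character.
\end{itemize}
Also, $L$ acts on $X_3$ by multiplication by $a$. Hence for $0\le i\le3$ there are characters $\xi_p$ of $X_i$ such that
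\begin{equation}\label{eq:equivariance}
W(px)=\xi_p(x)W(p)\qquad(p\in P_i,\ x\in X_i),
\end{equation}
and $p\mapsto\xi_p$ is a continuous injection on $P_{i+1}\bks P_i$.

Suppose that $\CZ(s_0,\cdot,\cdot)$ is identically zero. We show by induction on $i$ that there is a relatively invariant complex measure $\mu_i\neq0$ on $C\bks P_i$ for which $\Xi$ is integrable and
$$
\ell_i(W):=\int_{C\bks P_i}W\ud\mu_i=0\qquad\text{for all }W\in\CW(\pi).
$$
For $i=0$, the Iwasawa decomposition gives $\CZ(s_0,W,\phi)=\int_{K_H}\ell_0(\pi(h)W)\phi(h)\ud h$. The function $h\mapsto\ell_0(\pi(h)W)$ is continuous on $(P\cap K_H)\bks K_H$ and orthogonal to all sections, so it vanishes.

Assume the statement for $i$. Push the finite measure $W\mu_i$ forward to the character group of $X_i$ by $p\mapsto\xi_p$. By \eqref{eq:equivariance}, the Fourier transform of the image is $x\mapsto\ell_i(\pi(x)W)$, which is zero. So the integral of $W\mu_i$ along almost every coset $P_{i+1}p$ vanishes. Such an integral is a non-zero multiple of $\ell_{i+1}(\pi(p)W)$, for a suitable $\mu_{i+1}$.

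By Fubini's theorem $\Xi$ is integrable along almost every coset, hence also for $\mu_{i+1}$. So $\ell_{i+1}$ is defined on all of $\CW(\pi)$, and is continuous in the real case. Take a countable subset of $\CW(\pi)$ which spans it, or is dense in it in the real case. For some $p$, we have $\ell_{i+1}(\pi(p)W)=0$ for all $W$ in this subset. Thus $\ell_{i+1}=0$.

For $i=4$ we get $W(1)=0$ for all $W$, which is absurd. The last assertion follows by continuity and density.
\end{proof}

\subsection{Test functions}\label{sec:test}
Given $A_0>0$, the $K$-finite matrix coefficients of a discrete series representation are $O(\|g\|^{-A_0})$ as soon as all the differences $a_i-a_{i+1}$ are large enough (\cite{Mi}). We choose $A_0$ so large that the integrals \eqref{eq:abs-local} and \eqref{eq:abs-global} below converge for $-\frac12\le\Re(s)\le\frac32$. This choice depends only on $E$, and it determines the constant $c_0$.

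\begin{lm}\label{lm:coefficient}
Let $0\le\Re(s_0)\le1$. Suppose that $\pi$ is supercuspidal, or that $\nu$ is real and $\pi$ is a discrete series representation with $a_i-a_{i+1}\ge c_0$. There are a section $\phi$ and a left translate $f$ of a $K$-finite matrix coefficient of $\pi$ such that
$$
\int_Hf(h)\phi_{s_0}(h)\ud h\ne0 .
$$
\end{lm}

\begin{proof}
The Whittaker functional of a generic square-integrable representation is given by integrating matrix coefficients over $N$ (\cite[Chapter 15]{Wa}, \cite{De}). So the function $W$ of Lemma \ref{lm:nonzero} has the form $W(g)=\int_Nf_1(ng)\psi_N(n)^{-1}\ud n$, with $f_1$ a $K$-finite matrix coefficient. Granting absolute convergence, we obtain
$$
0\ne\CZ(s_0,W,\phi)=\int_{N/C}\psi_N(n)^{-1}\int_Hf_1(nh)\phi_{s_0}(h)\ud h\ud n,
$$
and we may take $f(g)=f_1(ng)$ for a suitable $n$.

To check convergence, choose an affine space $Y\subset N$ such that $Y\times N_H\to N$ is an isomorphism. The integral of the absolute values is
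\begin{equation}\label{eq:abs-local}
\int_Y\int_H|f_1(yh)|\,\phi^\flat(h)\ud h\ud y .
\end{equation}
Orbits of a unipotent group on the affine variety $G/H$ are closed. Hence $Y\times H\to G$ is a closed immersion, and $\|y\|\|h\|$ is bounded by a fixed power of $\|yh\|$. By \eqref{eq:flat}, $\phi^\flat(h)$ is bounded by a fixed power of $\|h\|$. So \eqref{eq:abs-local} is finite if $f_1$ has compact support, or if $A_0$ is large.
\end{proof}

Next let $Q$ be a finite set of places outside $\Sigma_0\cup S$, all split in $E$. A subscript $Q$ denotes a product over $Q$. Write $\hat T$ for the Satake transform of an element $T$ of the spherical Hecke algebra of $G_Q$, and $\phi^\circ$ for the spherical section.

\begin{lm}\label{lm:hecke}
Let $\Re(s_0)\ge0$ and $T\ne0$. There is $g_Q\in G_Q$ such that $f_Q(g)=T(g^{-1}g_Q)$ satisfies $\int_{H_Q}f_Q(h)\phi^\circ_{s_0}(h)\ud h\ne0$.
\end{lm}

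\begin{proof}
Choose a tempered unramified representation $\pi$ of $G_Q$ with $\hat T(\pi)\ne0$, and let $W^\circ$ be its spherical Whittaker function. By the unramified calculation and the $H_Q$-invariance of the local integral,
$$
0\ne\CZ(s_0,\pi(T)W^\circ,\phi^\circ)=\int_{H_Q\bks G_Q}\CZ(s_0,\pi(g)W^\circ,\phi^g)\ud g,
$$
where $\phi^g_{s_0}(h_1)=\int_{H_Q}T(h^{-1}g)\phi_{s_0}^\circ(h_1h)\ud h$. So $\phi^g_{s_0}(h_1)\ne0$ for some $g$ and $h_1$. Take $g_Q=h_1g$.
\end{proof}

\section{Root numbers}\label{sec:sign}

\subsection{The auxiliary place}\label{sec:type}
Let $\Fo$ be the ring of integers of $F_{\nu_0}$, with maximal ideal $\Fp$ and residue field of order $q$. Identify $G_{\nu_0}$ with $\PGL_6(F_{\nu_0})$, so that $H_{\nu_0}$ is the standard $\PGSp_6(F_{\nu_0})$. Put $K(m)=1+M_6(\Fp^m)$ for $m\geq1$. For a $6\times6$ matrix $X$, let $X'$ be its diagonal block with indices $3,4$, and let $X''$ be the one with indices $1,2,5,6$. We embed $\SL_2$ in $\GSp_6$ as the block with indices $3,4$.

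Let $\eta$ be a unitary character of $F_{\nu_0}^\times$ of conductor exactly $\Fp^{2m}$. Then
$$
\theta(1+X)=\eta(1+\tr X''-2\tr X')
$$
is a character of $K(m)$, and it is normalized by $\SL_2(\Fo)$. If $1+X\in K(m)$ is a symplectic similitude with factor $\lambda$, then
$$
X_{ii}+X_{7-i,7-i}\equiv\lambda-1\pmod{\Fp^{2m}}\qquad(i=1,2,3),
$$
so that $\theta(1+X)=1$. Therefore $\theta$ extends to a character of $K(m)\SL_2(\Fo)$ which is trivial on $\SL_2(\Fo)$ and on the scalars in this group. Let $J_m$ be the image of the group in $G_{\nu_0}$. We have shown that
\begin{equation}\label{eq:type}
\theta|_{J_m\cap H_{\nu_0}}=1\qquad\text{and}\qquad J_mH_{\nu_0}=K(m)H_{\nu_0}.
\end{equation}

\begin{lm}\label{lm:type}
Let $\pi$ be an irreducible tempered representation of $G_{\nu_0}$ with a non-zero $(J_m,\theta)$-eigenvector. Then $\pi$ is an induced representation $\chi\times\pi_5$, where $\pi_5$ is a tempered representation of $\GL_5(F_{\nu_0})$ and $\chi$ is a unitary character equal to $\eta^{-2}$ on $1+\Fp^m$.
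\end{lm}

\begin{proof}
Let $R=\GL_2\times\GL_4$ be the Levi subgroup defined by the two blocks. Let $U$ and $\bar U$ be the unipotent radicals of the two parabolic subgroups with Levi subgroup $R$, and let $U(j)$, $\bar U(j)$ be their subgroups with entries in $\Fp^j$.

We first show that a non-zero $(K(m),\theta)$-eigenvector $v$ has non-zero image in the Jacquet module $\pi_U$. This is an instance of the theory of split strata \cite{BK}; we include the short argument, which is in the manner of Rodier \cite{Ro}. Let $p_j$ be the average over $U(m-j)$. Choose $a$ in the center of $R$ with $aU(j)a^{-1}=U(j-1)$, and let $\theta_j$ be the conjugate of $\theta$ on
$$
a^jK(m)a^{-j}=U(m-j)\,(R\cap K(m))\,\bar U(m+j).
$$
By this factorization, $p_{j+1}$ maps $\theta_j$-eigenvectors to $\theta_{j+1}$-eigenvectors. For $u=1+X\in U(m-1)$ and $\bar u=1+Y\in\bar U(m)$ we have
$$
u^{-1}\bar uu=1+Y+YX-XY-XYX\in K(m),
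$$
and $\theta(u^{-1}\bar uu)=\eta(1\pm3\tr XY)$. This is a non-trivial character of $\bar u$ unless $u\in U(m)$. So the average of $p_1v$ over $\bar U(m)$ is $q^{-8}v$, and $p_1$ is injective on $\theta_0$-eigenvectors. Conjugating by $a^j$, we see that $p_{j+1}$ is injective on $\theta_j$-eigenvectors. Hence $p_jv\ne0$ for all $j$, as required.

It follows that the normalized Jacquet module has an irreducible subquotient $\rho_2\otimes\rho_4$ with a non-zero vector which is fixed by $\SL_2(\Fo)$, and on which $R\cap K(m)$ acts by $(\eta\circ\det)^{-2}\otimes(\eta\circ\det)$. Thus $\rho_2$ is a twist of an unramified representation. Its cuspidal support consists of two characters $\chi,\chi'$, both equal to $\eta^{-2}$ on $1+\Fp^m$.

The representation $\rho_4\otimes\eta^{-1}$ has a vector fixed by the principal congruence subgroup of level $m$, and so does each member of its cuspidal support. So any character in the cuspidal support of $\rho_4$ equals $\eta$ on $1+\Fp^m$. Since $\eta^3$ is non-trivial on $1+\Fp^m$, such a character is not an unramified twist of $\chi$ or $\chi'$.

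As $\pi$ is induced from discrete series representations, we conclude that $\pi=\pi_2\times\pi_4$, where $\pi_2$ and $\pi_4$ are tempered with the cuspidal supports of $\rho_2$ and $\rho_4$. By the geometric lemma, $\pi_2\otimes\pi_4$ is the only subquotient of the Jacquet module whose first factor has support $\{\chi,\chi'\}$. Hence $\pi_2=\rho_2$ is a tempered twist of an unramified representation. That is, $\pi_2=\chi\times\chi'$ with $\chi,\chi'$ unitary. Take $\pi_5=\chi'\times\pi_4$.
\end{proof}

\subsection{The sign of the functional equation}

\begin{lm}\label{lm:tempered}
Let $\pi$ be a globally generic cuspidal representation of $G(\BA)$. Suppose that $\pi_\nu\cong\sigma_\nu$ for $\nu$ real or in $S$, and that $\pi$ is unramified at the finite places outside $S\cup\{\nu_0\}$. Then every $\pi_\nu$ is tempered.
\end{lm}

\begin{proof}
Only split places and unramified places are in question. Take a generic constituent of the restriction of $\pi$ to the unitary group. By \cite{KK05}, it has a base change $\Pi_1\boxplus\dots\boxplus\Pi_k$ to $\GL_6(\BA_E)$, compatible with local base change at these places and at the real places. The $\Pi_i$ are unitary, cuspidal and conjugate self-dual. Their infinitesimal characters are regular and lie in $\frac12+\BZ$. So each $\Pi_i$ is regular algebraic, after a twist by a conjugate self-dual character if its rank is odd. Such representations are tempered at all finite places by \cite[Theorem 1.2]{Ca}.
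\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\,\eqref{it:sign}]
The two extensions of the exterior cube to the $L$-group have traces $8$ and $-8$ at the Galois involution (\cite[Section 3.1]{Z}). So each is self-dual. Each is symplectic because its restriction to $\SL_6(\BC)$ is, and in particular has determinant one. The two are exchanged when $\pi$ is twisted by the quadratic character of $E/F$ composed with the similitude. Both $L$-functions therefore arise in the Langlands--Shahidi method for the quasi-split group ${}^2E_6$ (see \cite{KK11}).

By \cite[Theorem 3.5]{Sh}, for a large finite set $\Sigma$ of places,
$$
L^\Sigma(s,\pi,\e3)=\prod_{\nu\in\Sigma}\gamma(s,\pi_\nu,\e3,\psi_\nu)\cdot L^\Sigma(1-s,\pi,\e3).
$$
The gamma factors are multiplicative, and they are the Artin factors at real and unramified places. By Lemma \ref{lm:tempered}, the order of $L^\Sigma$ at $\frac12$ does not depend on $\Sigma$. It remains to compute the values $\gamma_\nu$ of the gamma factors at $s=\frac12$, for $\nu\notin S$.

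If $\pi_\nu$ is unramified, then $\gamma_\nu=1$, because $\e3$ is self-dual of determinant one.

At $\nu_0$, write $\pi_{\nu_0}=\chi\times\pi_5$, with $\chi\omega_{\pi_5}=1$. The exterior cube of its parameter is $\rho\oplus\rho^\vee$, where $\rho=\chi\otimes\e2\pi_5$ is tempered. The twisted exterior square gamma factors are the Artin factors (\cite{She}). Hence
$$
\gamma_{\nu_0}=\det\rho(-1)=\chi(-1)^{10}\,\omega_{\pi_5}(-1)^4=1 .
$$

At a real place, put $a_I=\sum_{i\in I}a_i\in\frac12+\BZ$ for a subset $I$ with three elements. The exterior cube of the parameter is the sum, over the ten subsets $I$ containing $1$, of the representations induced from the characters $(z/\bar z)^{a_I}$ of $\BC^\times$. Each has root number $(-1)^{|a_I|+1/2}$. This differs from $(-1)^{a_I+1/2}$ exactly when $a_I<0$. Since
$$
\sum_{I\ni1}(a_I+\tfrac12)=10a_1+4(a_2+\dots+a_6)+5=6a_1+5
$$
is even, we get $\gamma_\nu=(-1)^{n_\nu}$. This gives \eqref{eq:sign}.
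\end{proof}

\section{A limit formula}\label{sec:limit}

Fix $s_0$ with $0\le\Re(s_0)\le1$. Let $\Sigma$ be the union of $\Sigma_0$, $S$, $\{\nu_0\}$ and the real places. Fix a finite set $Q$ of split places outside $\Sigma$, and a non-zero spherical Hecke operator $T$ on $G_Q$.

We define a function $f$ on $G(\BA)$ and a section $\phi$ as tensor products. At the real places and in $S$, take the data given by Lemma \ref{lm:coefficient} for $\sigma_\nu$. At $Q$, take the data of Lemma \ref{lm:hecke}. At every other place, including $\nu_0$, take the characteristic function of $K_\nu$ and the spherical section. Then
\begin{equation}\label{eq:Psi}
\Psi(s):=\int_{H(\BA)}f(h)\phi_s(h)\ud h\quad\text{satisfies}\quad\Psi(s_0)\ne0 .
\end{equation}

For $\eta$ as in Section \ref{sec:type}, let $f^\eta$ be obtained from $f$ by replacing its component at $\nu_0$ with $\vol(J_m\cap H_{\nu_0})^{-1}\theta$, extended by zero outside $J_m$. For $h_0\in H(\BA)$, form the Poincar\'e series
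$$
\varphi_{\eta,h_0}(g)=\sum_{\gamma\in G(F)}f^\eta(h_0^{-1}\gamma g).
$$
The function $g\mapsto f^\eta(h_0^{-1}g)$ is integrable, right $K$-finite, and finite under the center of the enveloping algebra. So $\varphi_{\eta,h_0}$ is a cuspidal automorphic form (\cite{Mu}).

\begin{lm}\label{lm:spectrum}
The form $\varphi_{\eta,h_0}$ is a finite sum of factorizable vectors in cuspidal representations $\pi$, and these vectors are spherical at the finite places outside $S\cup\{\nu_0\}$. Each globally generic $\pi$ that occurs belongs to $\CF$ and satisfies $\hat T(\pi_Q)\neq0$. Its component $\pi_{\nu_0}$ is as in Lemma \ref{lm:type}.
\end{lm}

\begin{proof}
Forming the Poincar\'e series commutes with right translation. So $\varphi_{\eta,h_0}$ is $\sigma_\nu$-isotypic for $\nu$ real or in $S$, it is a $(J_m,\theta)$-eigenvector, and it is spherical at the other places. The function $f_Q$ is the image under $T$ of the characteristic function of $g_QK_Q$, so $\varphi_{\eta,h_0}$ lies in the image of $T$. Now apply Lemmas \ref{lm:tempered} and \ref{lm:type}.
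\end{proof}

Let $\Omega$ be a punctured disc about $s_0$, of radius less than $\frac12$, which contains no pole of $E(\cdot,\phi_s)$. For $s\in\Omega$ put
$$
\CE(h_0,s)=\int_{H(\BA)}f(h)E(h_0h,\phi_s)\ud h .
$$
By Lemma \ref{lm:spectrum} and \eqref{eq:euler}, the left side of the next formula is a weighted sum of exterior cube $L$-functions over $\CF$.

\begin{thm}\label{thm:limit}
For each $h_0\in H(\BA)$, as the conductor $\Fp^{2m}$ of $\eta$ grows,
$$
\CZ(s,\varphi_{\eta,h_0},\phi)\longrightarrow\CE(h_0,s).
$$
The convergence is uniform in $\eta$ of given conductor, and locally uniform in $s\in\Omega$.
\end{thm}

\begin{proof}
We first check that, for a compact subset $\Omega'\subset\Omega$ and $E^*(h)=\sup_{s\in\Omega'}|E(h,\phi_s)|$,
\begin{equation}\label{eq:abs-global}
\int_{H(F)\bks H(\BA)}\sum_{\gamma\in G(F)}|f(h_0^{-1}\gamma h)|\,E^*(h)\ud h<\infty .
\end{equation}
The groups $G$ and $H$ have the same maximal split torus and the same relative roots. So a Siegel set of $H$ lies in the product of a Siegel set of $G$ and a compact set. For $h$ in such a set and $\gamma\in G(F)$, we have $\|\gamma h\|\gg\|h\|$ and $\|\gamma h\|\gg\|\gamma\|\|h\|^{-1}$. Also $\sum_\gamma\|\gamma\|^{-b}<\infty$ for some $b$ (\cite[I.2.2]{MW}). As $|f(g)|\ll\|g\|^{-A_0}$, the sum in \eqref{eq:abs-global} is $O(\|h\|^{2b-A_0})$. By \eqref{eq:growth}, the integral is finite when $A_0\ge2b+B$.

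Since $|f^\eta|$ is bounded by a multiple of $|f|$, we may unfold:
\begin{equation}\label{eq:unfold}
\CZ(s,\varphi_{\eta,h_0},\phi)=\sum_{\gamma\in G(F)/H(F)}\int_{H(\BA)}f^\eta(h_0^{-1}\gamma h)E(h,\phi_s)\ud h .
\end{equation}
The Eisenstein series is right $K_{H,\nu_0}$-invariant. By the first part of \eqref{eq:type}, the term $\gamma=1$ is exactly $\CE(h_0,s)$.

For any $\gamma$, let $g$ be the component of $h_0^{-1}\gamma$ at $\nu_0$. The set $\{h\in H_{\nu_0}\colon gh\in J_m\}$ is empty unless $g\in K(m)H_{\nu_0}$. In that case it is a single coset $h_1(J_m\cap H_{\nu_0})$, and $\{h\in H_{\nu_0}\colon gh\in K_{\nu_0}\}=h_1K_{H,\nu_0}$. In view of the normalization of $f^\eta$, the term of $\gamma$ in \eqref{eq:unfold} is bounded on $\Omega'$ by
$$
\mathbf 1_{K(m)H_{\nu_0}}(g)\int_{H(\BA)}|f(h_0^{-1}\gamma h)|\,E^*(h)\ud h .
$$
These integrals do not depend on $\eta$, and their sum over $\gamma$ is \eqref{eq:abs-global}. The sets $K(m)H_{\nu_0}$ decrease to $H_{\nu_0}$, and $g\in H_{\nu_0}$ only if $\gamma\in H(F)$. By dominated convergence, the sum of the terms with $\gamma\ne1$ tends to zero.
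\end{proof}

\section{Zeros of the exterior cube $L$-function}\label{sec:zeros}

\subsection{The order of vanishing}
Let $\frac12\le\Re(z)\le1$ and $s_0=2z-1$. Put $d=1$ if $z=\frac12$, and $d=0$ otherwise.

\begin{thm}\label{thm:dense}
Assume that $a_{\nu,i}-a_{\nu,i+1}\ge c_0$ for all $\nu$ and $i$, and let $Q$ and $T$ be as in Section \ref{sec:limit}. For all large $m$ and every unitary character $\eta$ of conductor $\Fp^{2m}$, there is $\pi\in\CF$ such that $\pi_{\nu_0}$ is as in Lemma \ref{lm:type},
$$
\hat T(\pi_Q)\ne0\qquad\text{and}\qquad\ord_{s=z}L(s,\pi,\e3)\le d .
$$
\end{thm}

\begin{proof}
The function $\CE(h_0,s)$ is holomorphic in $s\in\Omega$, and continuous in $(h_0,s)$. Let $\CE_P$ be its constant term along $P$ in the variable $h_0$. The operator $D_y(s)$ acts by left translations, so it commutes with the integration against $f$. Lemma \ref{lm:constant} gives
$$
\bigl(D_y(s)\CE_P\bigr)(1,s)=c_y(s)\Psi(s).
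$$
By \eqref{eq:Psi}, the right side has order exactly $d$ at $s_0$ for a suitable $y$. The coefficients of $D_y(s)$ are entire. So for some $h_0$ and some $j\le d$, the $j$-th Laurent coefficient of $\CE(h_0,s)$ at $s_0$ is non-zero.

By Theorem \ref{thm:limit} and Cauchy's formula, the same coefficient of $\CZ(s,\varphi_{\eta,h_0},\phi)$ is non-zero for all large $m$ and all $\eta$. Therefore one of the factorizable vectors $\varphi\in\pi$ of Lemma \ref{lm:spectrum} satisfies
$$
\ord_{s=s_0}\CZ(s,\varphi,\phi)\le d .
$$
By Proposition \ref{pro:euler}, $\pi$ is globally generic. So $\pi\in\CF$, and it has the stated properties at $\nu_0$ and $Q$.

By Lemmas \ref{lm:tempered} and \ref{lm:convergence}, the local integrals in \eqref{eq:euler} are holomorphic for $\Re(s)>-1$, and \eqref{eq:euler} continues to this half-plane. The two zeta functions are finite and non-zero at $s_0$. Hence $\ord_{s=z}L^\Sigma(s,\pi,\e3)\le d$. The unramified factors at the places of $\Sigma$ are tempered, so they do not change the order.
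\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:dense} with $Q$ empty. The cuspidal support of $\pi_{\nu_0}$ contains a character of conductor $\Fp^{2m}$, so infinitely many different $\pi$ arise as $m$ grows. By Proposition \ref{pro:euler}, their $L$-functions are holomorphic at $z$. This proves \eqref{it:other}. At $z=\frac12$ the order is $0$ or $1$, and its parity is given by \eqref{it:sign}. This proves \eqref{it:even} and \eqref{it:odd}.
\end{proof}

\subsection{Galois representations}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $\rho=(\frac52,\frac32,\dots,-\frac52)$. For a large integer $n$, the infinitesimal characters
$$
\rho+n(25,-3,-4,-5,-6,-7)\qquad\text{and}\qquad\rho+n(7,3,2,1,-6,-7)
$$
are as regular as we wish. They have $n_\nu=0$ and $n_\nu=1$ respectively. Every discrete series $L$-packet of $G_\nu$ has a generic member. So we can choose the archimedean components with $\varepsilon(\CF)=(-1)^r$.

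For $\pi\in\CF$, the base change to $\GL_6(\BA_E)$ has a supercuspidal component, and so it is cuspidal. By \cite{CH} and \cite{Ca}, the representation $r_{\pi,\ell}$ is irreducible, has distinct Hodge--Tate weights, and is unramified outside $S$, $\nu_0$ and $\ell$. At the other split places, the eigenvalues of Frobenius are the Satake parameters of $\pi$, up to a common scalar and possibly inversion.

Let $\CG$ be the Zariski closure of the image. As the weights are distinct, the restriction to $\CG^\circ$ is multiplicity-free. So $r_{\pi,\ell}$ is induced from an extension $E'/E$ whose degree is the number of irreducible constituents of this restriction. The extension is unramified outside $S$, $\nu_0$ and $\ell$. By Hermite's theorem, it belongs to a finite list which does not depend on $\pi$.

For each $E'\ne E$ in the list, choose a split place of $F$, outside $\Sigma$ and prime to $\ell$, lying below a prime of $E$ that does not split completely in $E'$. If $\pi$ gives rise to $E'$, then Frobenius at this prime permutes the constituents non-trivially. So two of its eigenvalues differ by a non-trivial root of unity of order at most $6$. This is a proper closed condition on the Satake parameter.

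If $E'=E$, the derived group of $\CG^\circ$ is an irreducible connected semisimple subgroup of $\SL_6$. Up to conjugacy there are finitely many of these, and the proper ones have rank less than $5$. The semisimple conjugacy classes meeting their normalizers in $\PGL_6$ lie in a proper closed subset. We use one further split place for this condition.

Let $Q$ be the set of all the chosen places. Choose $T\ne0$ such that $\hat T$ vanishes whenever one of these conditions holds. Then the infinitely many representations given by Theorem \ref{thm:dense}, with $z=\frac12$, have $\CG\supset\SL_6$. Their order of vanishing is $r$ by Theorem \ref{thm:main}\,\eqref{it:sign}.
\end{proof}

\subsection{Example}
Take $F=\BQ(\sqrt3)$ and $E=\BQ(\sqrt3,\sqrt{-1})$. This extension is unramified at all finite places, so $S$ may consist of a single split place, carrying any supercuspidal representation of $\PGL_6$. Corollary \ref{cor:main} gives infinitely many $\pi$ of one fixed weight, ramified at just two fixed primes, for which $\e3r_{\pi,\ell}$ is irreducible of dimension $20$ and
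$$
L(\tfrac12,\pi,\e3)=0,\qquad L'(\tfrac12,\pi,\e3)\ne0 .
$$

\begin{thebibliography}{KK05}

\bibitem[BFH]{BFH} D. Bump, S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. 102 (1990).

\bibitem[BK]{BK} C. Bushnell and P. Kutzko, \emph{The admissible dual of $\GL(N)$ via compact open subgroups}, Ann. of Math. Studies 129, 1993.

\bibitem[Ca]{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem[CH]{CH} G. Chenevier and M. Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).

\bibitem[De]{De} P. Delorme, \emph{Formule de Plancherel pour les fonctions de Whittaker sur un groupe r\'eductif $p$-adique}, Ann. Inst. Fourier 63 (2013).

\bibitem[GMZ]{GMZ} Y. Ge, S. Mukherjee and J. Zhai, \emph{Multiplicity one for unitary Ginzburg--Rallis models over local fields}, arXiv:2610.36294.

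\bibitem[GR]{GR} D. Ginzburg and S. Rallis, \emph{The exterior cube $L$-function for $\GL(6)$}, Compositio Math. 123 (2000).

\bibitem[GK]{GK} B. Gross and S. Kudla, \emph{Heights and the central critical values of triple product $L$-functions}, Compositio Math. 81 (1992).

\bibitem[KK11]{KK11} H. Kim and W. Kim, \emph{On local $L$-functions and normalized intertwining operators II; quasi-split groups}, in On certain $L$-functions, Clay Math. Proc. 13, 2011.

\bibitem[KK05]{KK05} H. Kim and M. Krishnamurthy, \emph{Stable base change lift from unitary groups to $\GL_n$}, Int. Math. Res. Pap. (2005).

\bibitem[KR]{KR} S. Kudla and S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).

\bibitem[Mi]{Mi} D. Mili\v ci\'c, \emph{Asymptotic behavior of matrix coefficients of the discrete series}, Duke Math. J. 44 (1977).

\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, 1995.

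\bibitem[Mu]{Mu} G. Mui\'c, \emph{On a construction of certain classes of cuspidal automorphic forms via Poincar\'e series}, Math. Ann. 343 (2009).

\bibitem[MM]{MM} M. R. Murty and V. K. Murty, \emph{Mean values of derivatives of modular $L$-series}, Ann. of Math. 133 (1991).

\bibitem[PWZ]{PWZ} A. Pollack, C. Wan and M. Zydor, \emph{A $G_2$-period of a Fourier coefficient of an Eisenstein series on $E_6$}, arXiv:1804.07227.

\bibitem[PSP]{PSP} D. Prasad and R. Schulze-Pillot, \emph{Generalised form of a conjecture of Jacquet and a local consequence}, J. Reine Angew. Math. 616 (2008).

\bibitem[Ro]{Ro} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, in Non-commutative harmonic analysis, Lecture Notes in Math. 466, 1975.

\bibitem[Sh]{Sh} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).

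\bibitem[She]{She} D. She, \emph{Local Langlands correspondence for the twisted exterior and symmetric square $\epsilon$-factors of $\GL_n$}, Manuscripta Math.

\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem[WZ]{WZ} C. Wan and L. Zhang, \emph{The multiplicity problems for the unitary Ginzburg--Rallis models}, arXiv:1808.02203.

\bibitem[Z]{Z} L. Zhang, \emph{The exterior cubic $L$-function of $\GU(6)$ and unitary automorphic induction}, arXiv:1903.04322.

\end{thebibliography}

\end{document}
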